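\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\leqT}{\leq_{\rm T}}
\newcommand{\geqT}{\geq_{\rm T}}
\newcommand{\equivT}{\equiv_{\rm T}}
\newcommand{\RCA}{\mathrm{RCA}_0}
\newcommand{\ACA}{\mathrm{ACA}_0}
\newcommand{\ATR}{\mathrm{ATR}_0}
\newcommand{\PCA}{\Pi^1_1\text{-}\mathrm{CA}_0}
\newcommand{\MPT}{\text{-}\mathrm{MPT}}
\newcommand{\TD}{\text{-}\mathrm{TD}}
\newcommand{\DET}{\text{-}\mathrm{DET}}
\newcommand{\RAP}{\Pi_1\text{-}\mathrm{RAP}}
\newcommand{\bS}{\boldsymbol{\Sigma}}
\newcommand{\bP}{\boldsymbol{\Pi}}
\newcommand{\ran}{\operatorname{ran}}

\begin{document}

\title[Pointed trees and determinacy]{Martin's pointed tree theorem, Turing determinacy and determinacy, level by level}
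\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over $\ACA$, for every $n\geq 3$, Martin's pointed tree theorem for $\bP^0_n$ sets, Turing determinacy for $\bS^0_{n+1}$ sets and the determinacy of $\bS^0_n$ games are equivalent. The same holds over $\ATR$ at all Borel levels of the form $1+\nu+3$. For analytic sets, the pointed tree theorem is again equivalent to determinacy over $\ACA$.
\end{abstract}

\maketitle

\section{Introduction}

Call a set of reals \emph{cofinal} if every real is computable from one of its members. Call a perfect tree \emph{pointed} if each of its paths computes it. The \emph{cone} above $y$ is the set $\{x\mid x\geqT y\}$. The following result goes back to 1968.

\begin{theorem}[Martin \cite{Ma68}]\label{thm:martin}
If all games are determined, then every cofinal set contains the paths of some pointed tree. In particular, every cofinal set closed under $\equivT$ contains a cone.
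\end{theorem}

Many uses of determinacy in recursion theory pass through this theorem, and one wants to know whether its conclusions give determinacy back. Harrington \cite{Ha78} showed that they do for analytic sets, and Woodin that they do in $L(\mathbb R)$; see \cite{PWY}. Both arguments go through large cardinals. For Borel sets all these statements are theorems of $\mathrm{ZFC}$, so the question becomes one of reverse mathematics.

\begin{definition}
For a pointclass $\Gamma$, the principle $\Gamma\MPT$ says that every cofinal subset of $\omega^\omega$ in $\Gamma$ contains $[T]$ for some pointed tree $T$.
\end{definition}

\begin{definition}
\emph{Turing determinacy}, $\Gamma\TD$, says that every cofinal set in $\Gamma$ that is closed under $\equivT$ contains a cone.
\end{definition}

The bottom of the hierarchy is understood. Over $\ACA$, Montalb\'an and Shore \cite{MS} proved that $\bS^0_3\TD$ is equivalent to $\ATR$, and H\"olzl, Stephan and Yu \cite{HSY} proved the same for $\bP^0_1\MPT$. So both are equivalent to open determinacy.

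Higher up, the known bounds do not meet. By Martin's refinement of the work of Friedman \cite{Fr}, second order arithmetic does not prove $\bS^0_5\TD$. Montalb\'an and Shore showed that $\bS^0_4\TD$ is provable in $\Pi^1_3$-$\mathrm{CA}_0$ but not in $\Delta^1_3$-$\mathrm{CA}_0$. Their results leave open whether it implies $\bS^0_3$ determinacy, and even whether it implies $\PCA$ over $\ACA$. The games themselves have been calibrated exactly, by Welch \cite{We} at the third level and by Hachtman \cite{Hac} from the fourth level on.

We close this gap. Theorem~\ref{thm:main} says that over $\ACA$, for every $n\geq 3$,
\[
\bS^0_n\DET\iff\bP^0_n\MPT\iff\bS^0_{n+1}\MPT\iff\bS^0_{n+1}\TD .
\]
Over $\ATR$ the same is true with any ordinal $1+\nu+3$ in place of $n$. The equivalence fails for $n=2$, and it fails over $\RCA$. Theorem~\ref{thm:analytic} adds that $\bS^1_1\MPT$ and $\bS^1_1\DET$ are equivalent over $\ACA$, by an argument that does not use sharps. We do not treat the levels $\mu$, $\mu+1$ and $\mu+2$ for limit $\mu$, and we do not decide whether full Turing determinacy implies $\mathrm{AD}$.

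Like Friedman, Martin, Montalb\'an and Shore, we try to separate the theories of levels of $L$ from their jumps by an invariant Borel set. This needs a test by which a Turing degree can expose an ill-founded model. The test must have exactly the complexity of the games, and it must never reject a well-founded model. We give one definition for all levels and show that any ill-founded model which passes it yields the hypothesis of Welch's or Hachtman's determinacy theorem. The comparison of $\Sigma_2$ theories at the third level is Welch's idea, and the use of a failure of $\Pi_1$ reflection at higher levels is Hachtman's. Both used them in games.

\bigskip

Section 2 fixes notation and quotes what we need. Section 3 derives $\PCA$ from $\bS^0_4\TD$ over $\ATR$. Section 4 derives determinacy over $\PCA$. Section 5 assembles the equivalences over $\ACA$ and treats analytic sets.

\section{Preliminaries}

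\subsection{General notations}
$\Phi_e$ is the $e$-th Turing functional. A perfect tree $T$ computes an embedding of $2^{<\omega}$ into itself. For $u\in 2^\omega$, let $T(u)$ be the path that this embedding assigns to $u$. The map $u\mapsto T(u)$ is continuous, and $T(u)\equivT T\oplus u$ if $T$ is pointed.

For a countable well-ordering $k$, let $x^{(k)}$ be the jump of $x$ iterated along $k$. Put $\rho=1+k+2$. A property that is $\Sigma^0_3$ in $x^{(k)}$ defines a $\bS^0_\rho$ set of reals $x$, and one that is $\Sigma^0_4$ in $x^{(k)}$ defines a $\bS^0_{\rho+1}$ set. We use $k=0$, where $\rho=3$, and $k=\nu+1$, where $\rho=1+\nu+3$.

\subsection{Reverse mathematics}
Our reference is Simpson \cite{Si}. The system $\ATR$ handles Borel codes and the constructible hierarchy. It proves $\Sigma^1_1$ choice, that well-foundedness is not $\bS^1_1$, and that every real belongs to a countable coded $\omega$-model of $\Sigma^1_1$-$\mathrm{DC}_0$ \cite[V.8, V.1, VIII.4]{Si}. The system $\PCA$ provides well-founded parts, an admissible ordinal above any given one, and Shoenfield absoluteness \cite[VII.4]{Si}.

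\begin{theorem}[Montalb\'an and Shore \cite{MS}]\label{thm:MS}
Over $\ACA$, $\bS^0_3\TD$ is equivalent to $\ATR$.
\end{theorem}

\subsection{Game theory}
In the game $G_A$, player {\bf I} wins if the play belongs to $A$. The principle $\Gamma\DET$ says that $G_A$ is determined for all $A\in\Gamma$. We write $\sigma*\tau$ for the play produced by two strategies. The next lemma is Martin's argument, and we include it to check the levels.

\begin{lemma}\label{lem:easy}
Over $\ACA$ for finite $\rho\geq 2$, and over $\ATR$ for infinite $\rho$,
\[
\bS^0_\rho\DET\Rightarrow\bP^0_\rho\MPT\Rightarrow\bS^0_{\rho+1}\MPT\Rightarrow\bS^0_{\rho+1}\TD .
\]
Also, $\bS^1_1\DET$ implies $\bS^1_1\MPT$ over $\ACA$.
\end{lemma}
\begin{proof}
Let $A$ be cofinal and $\bP^0_\rho$, or cofinal and analytic. Player {\bf I} plays an index $e$ followed by a real $x$, and {\bf II} plays $y\in2^\omega$. Let {\bf I} win if $x\in A$ and $\Phi_e^x=y$. This payoff is in the same class as $A$.

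Given a strategy $\tau$ for {\bf II}, take $x\in A$ with $x\geqT\tau$. By the recursion theorem, some $e$ makes $\Phi^x_e$ equal to the answer of $\tau$ to $e,x$. So $\tau$ is not winning, and {\bf I} has a winning strategy $\sigma$, which we code in $2^\omega$. Its answers to the reals $\sigma\oplus u$ are the paths of a $\sigma$-recursive tree. They belong to $A$, are distinct for distinct $u$, and compute $\sigma$. So this tree is pointed.

If $A=\bigcup_iA_i$ is cofinal and each $A_i$ is $\bP^0_\rho$, apply $\bP^0_\rho\MPT$ to $\{i^\frown x\mid x\in A_i\}$ and keep the part of the tree above one node $\langle i\rangle$. Finally, a pointed tree $T$ has a path in each degree above that of $T$.
\end{proof}

\subsection{Constructibility}
Fix a real $z$. We write $L_\gamma$ for $L_\gamma[z]$, and all formulas may mention $z$. The least admissible ordinal above $s$ is $s^*$, while $\lambda^+$ denotes a cardinal successor. We use condensation and acceptability freely.

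Let $h$ be the usual $\Sigma_1$ Skolem function, which is uniform for limit levels and absolute upwards. Its first argument codes a formula together with a parameter. Thus $\{h(a,v)\mid a\in L_\kappa\}$ is the $\Sigma_1$ hull of $L_\kappa\cup\{v\}$ when $\kappa$ is a limit. Recall that $L_\zeta\prec_1L_s$ with $\zeta<s$ makes $\zeta$ admissible.

Fix a sentence whose transitive models are the levels $L_\gamma$ with $\gamma>\omega$ closed under addition. We take it strong enough to prove the finitely many standard facts about levels that are used below. A \emph{model} is a countable $\omega$-model of this sentence in which $z$ is interpreted correctly. It is \emph{computable from} $x$ if its elementary diagram is. A pointwise definable model is computable from its theory.

An ordinal of a model $N$ is \emph{standard} if it is well-founded. If $N$ is ill-founded, then its standard ordinals form an admissible ordinal $\beta$, and we call $L_\beta$ the \emph{standard part} of $N$. \emph{Overspill} is the fact that a set of ordinals in $N$ which is unbounded in $\beta$ has nonstandard members below any given nonstandard ordinal.

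A version of the next lemma is due to S.~Friedman and Welch \cite{FW}.

\begin{lemma}\label{lem:skolem}
There is a $\Sigma_2$ formula that defines a partial function $g(i,v)$ in every limit level $L_s$, and $g$ is a $\Sigma_2$ Skolem function for $L_s$ whenever $L_s$ satisfies that every set is countable.
\end{lemma}
\begin{proof}
It is enough to choose, uniformly, a witness $u$ for a $\Pi_1$ formula $\psi(u,v)$. Call $\sigma<s$ \emph{stable} if $L_\sigma\prec_1L_s$; this is a $\Pi_1$ property. Let $H(\sigma,v)$ be the $\Sigma_1$ hull of $\{\sigma,v\}$, with its enumeration by $h$. Call $\sigma$ a \emph{base} if $H(\sigma,v)$ contains a witness and either $\sigma=0$, or $\sigma$ is stable, $v\in L_\sigma$ and $L_\sigma$ contains no witness. This is a $\Sigma_2$ property. There is at most one base, because $H(\sigma,v)\subseteq L_{\sigma'}$ whenever $\sigma'>\sigma$ is stable and $v\in L_{\sigma'}$.

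Choose the first witness in the enumeration of $H(\sigma,v)$, where $\sigma$ is the base. This is again $\Sigma_2$, since each of the finitely many earlier indices either gives no value, which is $\Pi_1$, or gives a non-witness, which is $\Sigma_1$.

Suppose that every set is countable and that a witness exists. Let $\sigma<s$ be the supremum of $0$ and of the stable ordinals whose level contains $v$ but no witness. The hull $H(\sigma,v)$ is transitive, so it is a level $L_{\sigma'}\prec_1L_s$ with $\sigma'>\sigma$. By the choice of $\sigma$ it contains a witness. So $\sigma$ is a base.
\end{proof}

We quote two determinacy theorems in relativized form. Their proofs take $z$ and the well-ordering $\nu$ as parameters and go through in $\PCA$; see also \cite{Hac2}.

\begin{theorem}[Welch {\cite[Section 2]{We}}]\label{thm:welch}
Suppose that an ill-founded $\omega$-model of $\mathrm{KP}+V=L[z]$ has standard ordinals $\zeta_0\leq\zeta_1\leq\cdots$ and nonstandard ordinals $s_0>s_1>\cdots$, and satisfies $L_{\zeta_n}\prec_2L_{s_n}$ for all $n$. Then all $\Sigma^0_3(z)$ games are determined.
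\end{theorem}

Hachtman's principle $\RAP_\nu$ says that $U=\mathcal P^\nu(\omega)$ and $\mathcal P(U)$ exist, and that for every $Q\subseteq\mathcal P(U)$ and every $\Pi_1$ formula $\varphi$ true of $Q$ there is an admissible set $K$ such that $U,Q\cap K\in K$ and $K\models$ ``$\mathcal P(U)$ exists and $\varphi(Q\cap K)$''.

\begin{theorem}[Hachtman \cite{Hac}]\label{thm:hachtman}
Let $\nu$ be a $z$-recursive well-ordering. If a limit level $L_\delta$ satisfies $\RAP_\nu$, then all $\Sigma^0_{1+\nu+3}(z)$ games are determined.
\end{theorem}

Say that $s$ \emph{reflects} $(Q,\varphi)$ \emph{over} $\lambda$ if $Q\cap L_s\in L_{s^*}$ and
\[
L_{s^*}\models s=\lambda^+\wedge\varphi(Q\cap L_s).
\]
If a limit level satisfies $\kappa=\lambda^+$, then $L_\kappa\models\mathrm{ZF}^-$, so $\kappa$ is a limit of admissibles. In that case ``no $s<\kappa$ reflects $(Q,\varphi)$ over $\lambda$'' is a first order statement about $(L_\kappa,Q)$.

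Call a limit ordinal $\delta$ \emph{$\nu$-good} if $L_\delta$ has cardinals $\lambda=\omega_\nu$ and $\kappa=\omega_{\nu+1}$, and whenever $Q\in L_\delta$, $Q\subseteq L_\kappa$, $\varphi$ is $\Pi_1$ and $L_\delta\models\varphi(Q)$, some $s<\kappa$ reflects $(Q,\varphi)$ over $\lambda$.

\begin{corollary}\label{cor:good}
If there is a $\nu$-good ordinal, then all $\Sigma^0_{1+\nu+3}(z)$ games are determined.
\end{corollary}
\begin{proof}
In a good level we have $U\subseteq L_\lambda$ and $\mathcal P(U)\subseteq L_\kappa$. If $s$ reflects $(Q,\varphi)$, then $U\in L_s$, and every subset of $U$ in $L_{s^*}$ lies in $L_s$. So $K=L_{s^*}$ is as required by $\RAP_\nu$.
\end{proof}

\section{Over $\ATR$}

Let $(T_e)$ be a uniformly $z$-recursive list of trees on $\omega$ for which well-foundedness is $\Pi^1_1(z)$-complete. Put
\[
X_0=\{x\mid\text{for some $e$, $(x\oplus z)'$ computes a path of $T_e$ and $x\oplus z$ does not}\}.
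\]
This set is $\Sigma^0_4(z)$ and closed under $\equivT$.

\begin{lemma}\label{lem:cofinal}
Over $\ACA$, if the set $\{e\mid T_e\text{ is well-founded}\}$ does not exist, then $X_0$ is cofinal.
\end{lemma}
\begin{proof}
Let $y\geqT z$. Some $T_e$ has a path but no $y$-recursive path, since otherwise the set in question would be arithmetical in $y$. Let $d\in2^\omega$ code such a path. We build $u=\bigcup_i\sigma_i$ as in Friedberg's jump inversion theorem.

Start with the empty string $\sigma_0$. Given $\sigma_i$, use $y'$ to find the first pair $(\tau,m)$ with $\tau\succeq\sigma_i$ such that either $\Phi_i^{y\oplus\tau}$ computes a string of length $m$ outside $T_e$, or no extension of $\tau$ makes it compute a string of length $m$. Such a pair exists, as otherwise $y$ would compute a path of $T_e$ by successive extensions. Put $\sigma_{i+1}=\tau^\frown d(i)$.

The real $x=y\oplus u$ computes no path of $T_e$. Its jump recovers the construction and so computes $d$. Hence $x\in X_0$.
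\end{proof}

\begin{lemma}\label{lem:cocofinal}
Over $\ATR$, the complement of $X_0$ is cofinal.
\end{lemma}
\begin{proof}
Given $y$, take a countable coded $\omega$-model $\mathcal S$ of $\Sigma^1_1$-$\mathrm{DC}_0$ that contains $y\oplus z$. We build $x$ column by column. A \emph{condition} is a finite sequence of binary reals of $\mathcal S$ whose first term codes $y\oplus z$.

A condition $p$ \emph{decides} $n$ if either $\Phi_n(n)$ converges using only the columns of $p$, or no finite oracle compatible with $p$ makes it converge. This is arithmetical in $p$, and every condition has an extension that decides $n$. Say that $p$ \emph{$i$-yields} a string $\sigma$ if $\Phi_i$ computes $\sigma$ from answers about the jump that are decided by $p$. Let $D_{i,e}$ consist of those $p$ such that either $p$ $i$-yields a string outside $T_e$, or for some $m$ no extension of $p$ $i$-yields a string of length $m$.

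Arithmetically in the code of $\mathcal S$, build a chain of conditions that lists all binary reals of $\mathcal S$, decides every $n$, and for all $i,e$ has a term that either lies in $D_{i,e}$ or has no extension in it. Let $x$ be its union. Then $x\geqT y\oplus z$, and $x'$ agrees with all decisions.

Suppose that $\Phi_i^{x'}$ is a path of $T_e$. No term of the chain lies in $D_{i,e}$, so some term $p$ has no extension in $D_{i,e}$. Thus every extension of $p$ has further extensions that $i$-yield arbitrarily long strings, and all these strings lie on $T_e$. By $\Sigma^1_1$ dependent choice, $\mathcal S$ contains a chain above $p$ whose $m$-th term $i$-yields a string of length $m$. These strings form a path of $T_e$ in $\mathcal S$, and $x$ computes this path. So $x\notin X_0$.
\end{proof}

\begin{theorem}\label{thm:pca}
Over $\ATR$, $\bS^0_4\TD$ implies $\PCA$.
\end{theorem}
\begin{proof}
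If $\Pi^1_1(z)$ comprehension fails, then $X_0$ is cofinal by Lemma~\ref{lem:cofinal} and contains no cone by Lemma~\ref{lem:cocofinal}.
\end{proof}

\section{Over $\PCA$}

Throughout this section we work in $\PCA$. Let $k$ be $0$ or a successor $\nu+1$, given by a $z$-recursive well-ordering in which successors and limits can be recognized. Put $\rho=1+k+2$.

We first define the test. When $k>0$, a challenger may claim that a certain level $L_\kappa$ is an initial segment of $N$ but is too long to be coded in $N$.

\begin{definition}\label{def:test}
Let $x\geqT z$, and let $N$ be a model computable from $x$. A \emph{challenge} to $N$ consists of a model $M$ computable from $x$, ordinals $\lambda,\kappa$ of $M$, and an $x^{(k)}$-recursive map $\pi$ such that:
\begin{enumerate}
\item[(C1)] In $M$, $\omega\leq\lambda<\kappa$, the ordinal $\kappa$ is admissible, $L_\kappa$ satisfies that every set has size at most $\lambda$, and there is a bijection from $\lambda$ onto $\kappa$.
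\item[(C2)] $\pi$ is an isomorphism from $L^M_\kappa$ onto a transitive subset of $N$.
\item[(C3)] Let $f$ be the $<_L$-least bijection from $\lambda$ onto $\kappa$ in $M$, and let $R=\{(u,v)\mid f(u)<f(v)\}$. No relation on $\pi\lambda$ in $N$ corresponds to $R$ under $\pi$.
\end{enumerate}
An ordinal $s$ of $N$ is a \emph{copy} of $\kappa$ if $\ran\pi\subseteq L_s^N$, the ordinal $s^*$ exists in $N$, $L^N_{s^*}\models s=(\pi\lambda)^+$, and for all $\Sigma_1$ formulas $\psi$ and all $a\in L_\kappa^M$,
\begin{equation}\label{eq:copy}
L^N_{s^*}\models\psi(\pi a,s)\quad\Longrightarrow\quad M\models\psi(a,\kappa).
\end{equation}
The challenge \emph{succeeds} if either there is no copy, or there are a copy $r$, an element $a\in L^M_\kappa$ and a $\Pi_1$ formula $\varphi$ such that:
\begin{enumerate}
\item[(S1)] Some ordinal of $N$ below $r$ lies outside $\ran\pi$.
\item[(S2)] In $L^N_{r^*}$, the value $h(\pi a,r)$ is defined and is a subset of $L_r$, and no $s<r$ reflects $(h(\pi a,r),\varphi)$ over $\pi\lambda$.
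\item[(S3)] For every copy $s$, if $h(\pi a,s)$ is defined in $L^N_{s^*}$, then $L^N_{s^*}\models\varphi(h(\pi a,s))$.
\end{enumerate}
We say that $x$ \emph{refutes} $N$ if $x^{(k)}$ computes an infinite descending sequence of ordinals of $N$, or if $k>0$ and some challenge to $N$ succeeds.
\end{definition}

\begin{lemma}\label{lem:complexity}
The set $X$ of all $x$ such that $x\oplus z$ is Turing equivalent to the theory of a pointwise definable model that it does not refute is $\Sigma^0_{\rho+1}(z)$ and closed under $\equivT$.
\end{lemma}
\begin{proof}
Replace $x$ by $x\oplus z$ and put $w=x^{(k)}$. It is $\Pi^0_2(x)$ to say that an index gives the diagram of a model, or the theory of a pointwise definable one. For fixed indices and elements, (C1)--(C3) are $\Pi^0_2(w)$. Once $\pi$ is total, being a copy and lying outside $\ran\pi$ are $\Pi^0_1(w)$. Hence ``there is no copy'' and (S3) are $\Pi^0_2(w)$, while (S2) is decidable. So is the comparison of two ordinals, and it is $\Pi^0_2(w)$ to say that an index gives a descending sequence.

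Thus refutation is $\Sigma^0_3(w)$ and $X$ is $\Sigma^0_4(w)$. The definition depends only on the degree of $x$.
\end{proof}

\begin{lemma}\label{lem:hull}
Consider a challenge in which $M$ or $N$ is well-founded, so that $L_\kappa^M$ is a true level $L_\kappa$. For each copy $s$ there are a limit ordinal $\delta(s)$ with $\kappa<\delta(s)\leq\kappa^*$ and a $\Sigma_1$-elementary map
\[
j_s\colon L_{\delta(s)}\to L^N_{s^*}
\]
that extends $\pi$, sends $\kappa$ to $s$, and has range $\{h(\pi a,s)\mid a\in L_\kappa\}$. Moreover $L_{\delta(s)}\models\kappa=\lambda^+$.
\end{lemma}
\begin{proof}
Let $H=\{h(\pi a,s)\mid a\in L_\kappa\}\prec_1L^N_{s^*}$. It is $\Sigma_1$ to say that two values of $h$ are defined and stand in one of the relations $\in$, $\notin$, $=$, $\neq$. So by \eqref{eq:copy} the assignment $h(\pi a,s)\mapsto h(a,\kappa)^M$ embeds $H$ into $M$. Hence $H$ is well-founded, whichever of $M$ and $N$ is, and it collapses to a limit level $L_{\delta(s)}$. Let $j_s$ be the inverse of the collapse.

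Suppose that $h(\pi a,s)\in L_s^N$. By \eqref{eq:copy}, $h(a,\kappa)^M$ is some $b\in L_\kappa$. The $\Sigma_1$ statement $h(a,\kappa)\neq b$ fails in $M$, so $h(\pi a,s)=\pi b$. Thus $H\cap L^N_s=\ran\pi$, which shows that $j_s$ extends $\pi$ and sends $\kappa$ to $s$.

The $\Pi_1$ statements that no admissible ordinal lies above $s$ and that $\pi\lambda$ cannot be mapped onto $s$ pass down along $j_s$. The first gives $\delta(s)\leq\kappa^*$. The second, with (C1), gives $\kappa=\lambda^+$ in $L_{\delta(s)}$.
\end{proof}

Call $\gamma$ \emph{suitable} if $\gamma=\alpha\cdot\omega$ for an admissible $\alpha$ such that $L_\alpha$ and $L_\gamma$ are pointwise definable. Then $L_\alpha$ is countable in $L_\gamma$, and the theory of $L_\gamma$ computes each real of $L_\gamma$.

\begin{lemma}\label{lem:suitable}
Every real $y\in L[z]$ lies in $L_\gamma$ for some suitable $\gamma$. If $\gamma=\alpha\cdot\omega$ is suitable and $t$ is the theory of $L_\gamma$, then a model computable from $t'$ is either a level $L_\xi$ with $\xi\leq\gamma$, or is ill-founded with standard part $L_\beta$ for some $\beta\leq\alpha$.
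\end{lemma}
\begin{proof}
Let $y\in L_{\eta+1}\setminus L_\eta$, and put $\alpha=\eta^*$. Then $\eta$ is countable in $L_\alpha$. Let $\eta_0\leq\eta$ be the supremum of $\omega$ and the admissibles below $\alpha$. It is definable and countable in $L_\alpha$. So the definable elements of $L_\alpha$ include $\eta_0+1$, and they collapse to an admissible level above $\eta_0$, which must be $L_\alpha$. Thus $L_\alpha$ is pointwise definable. In the same way the definable elements of $L_\gamma$ include $\alpha+1$ and collapse to a level closed under addition, which must be $L_\gamma$.

If $\gamma$ were a standard ordinal of a model computable from $t'$, then that model would contain $t''$, which is impossible. So its standard ordinals have order type at most $\gamma$. The largest admissible ordinal $\leq\gamma$ is $\alpha$.
\end{proof}

In the next four lemmas, $\gamma=\alpha\cdot\omega$ is suitable and $t$ is the theory of $L_\gamma$.

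\begin{lemma}\label{lem:sound}
$t$ does not refute $L_\gamma$.
\end{lemma}
\begin{proof}
There is no descending sequence in $N=L_\gamma$, so consider a challenge. By (C2), $\kappa$ is standard in $M$ and $\pi$ is the identity on $L_\kappa$. By (C3), $R\notin L_\gamma$. So Lemma~\ref{lem:suitable} shows that $M$ is ill-founded with standard part $L_\beta$, where $\beta\leq\alpha$, and that $f\notin L_\beta$.

Since $f$ is least, $L_\beta$ contains no bijection from $\lambda$ onto $\kappa$. Also $\kappa^*\leq\beta<\gamma$. Hence $L_{\kappa^*}\models\kappa=\lambda^+$. The $\Sigma_1$ facts of $L_{\kappa^*}$ persist to $M$, so $\kappa$ itself is a copy.

Suppose that $r$, $a$ and $\varphi$ satisfy (S1)--(S3). By (S1), $\kappa<r$. By Lemma~\ref{lem:hull}, $Q=h(a,\kappa)$ is defined in $L_{\delta(r)}$, and $j_r(Q)=h(a,r)$. As $j_r$ is the identity on $L_\kappa$ and sends $\kappa$ to $r$, we have $Q=h(a,r)\cap L_\kappa$. Since $\delta(r)\leq\kappa^*$, the value $h(a,\kappa)$ is defined in $L_{\kappa^*}$ and equals $Q$ there. Now (S3) for the copy $\kappa$ gives $L_{\kappa^*}\models\varphi(Q)$. So $\kappa$ reflects $(h(a,r),\varphi)$ over $\lambda$, which contradicts (S2).
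\end{proof}

Now put $x=t'$. Let $N$ be an ill-founded model computable from $x$, with standard part $L_\beta$. Recall that $\beta\leq\alpha$.

\begin{lemma}\label{lem:zero}
If $k=0$ and $x$ does not refute $N$, then all $\Sigma^0_3(z)$ games are determined.
\end{lemma}
\begin{proof}
If $L_\beta$ has an uncountable cardinal, then its $L_{\omega_1}$ is a transitive model of $\mathrm{ZF}^-$. Davis's proof of $\Sigma^0_3$ determinacy \cite{Da} works there, and the strategies are winning by $\Pi^1_1$ absoluteness. So assume that every set is countable in $L_\beta$.

\smallskip
\noindent\emph{Claim.} For every $p<\beta$ and every nonstandard $b$, there are a standard $\zeta>p$ and a nonstandard limit $s\leq b$ such that $N\models L_\zeta\prec_2L_s$.

\smallskip
\noindent\emph{Subproof.} The theory of $(L_\beta,p)$ lies in $L_\gamma$, so $x$ computes it. Starting from $s=b$, repeat the following $x$-recursive step. If $s$ is a successor, pass to its predecessor. If $s$ is a limit, search for a $\Pi_1$ formula $\psi$ such that $\exists u\,\psi(u,p)$ holds in $L_s^N$ and fails in $L_\beta$. Then pass to the least $s'$ such that $L^N_{s'}$ contains a witness in the sense of $L^N_s$. We have $s'<s$. Moreover $s'$ is nonstandard, because a witness in $L_\beta$ would remain one in the sense of $L_\beta$.

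Since $x$ does not refute $N$, the search fails at some nonstandard limit $s\leq b$. So every $\Sigma_2$ statement about $p$ that holds in $L^N_s$ holds in $L_\beta$. In particular, every set is countable in $L_s^N$.

Let $G=\{g(i,p)\mid i\in\omega\}$, computed in $L_s^N$ with the function $g$ of Lemma~\ref{lem:skolem}. In $N$, the set $G$ is transitive and $\Sigma_2$-elementary in $L_s$, so it is a level $L_\zeta$ with $\zeta>p$. It is $\Sigma_2$ to say that two values of $g$ are defined and stand in one of the relations $\in$, $\notin$, $=$, $\neq$. Therefore $g(i,p)\mapsto g(i,p)^{L_\beta}$ embeds $G$ into $L_\beta$, and $\zeta$ is standard.\hfill$\Diamond$

\smallskip
By the Claim we can choose pairs $(\zeta_n,s_n)$ with $\zeta_n$ increasing and $s_n$ decreasing. The ordinal $\zeta_0$ is admissible, and by $\Sigma_1$-elementarity it is a limit of admissibles. By $\Sigma_2$-elementarity so is $s_0$. Take an admissible ordinal $c$ of $N$ with $s_1<c<s_0$. Theorem~\ref{thm:welch} applies to $L_c^N$ and the pairs with $n\geq1$.
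\end{proof}

For $i\leq k$, let $\kappa_i$ be the cardinal $\omega_i$ of $L_\beta$ if it exists, and let $\kappa_i=\beta$ otherwise. Let $\pi_i$ be the inclusion of $L_{\kappa_i}$ into $N$, viewed as a map from names in $L_\gamma$ to names in $N$.

\begin{lemma}\label{lem:identify}
$\pi_i\leqT x^{(i)}$ for all $i\leq k$.
\end{lemma}
\begin{proof}
The map $\pi_0$ is defined on the hereditarily finite sets and is $x$-recursive. We may stop the induction once $\kappa_i=\beta$.

Suppose that $\kappa_i<\beta$ and that we know the name of $\kappa_i$ in $N$. Given $a\in L_{\kappa_{i+1}}$, use $t$ to find a relation $E\in L_\beta$ on $\kappa_i$ that codes the transitive closure of $\{a\}$. Using $(\pi_i\oplus x)'$, search for the relation on $\kappa_i$ in $N$ that corresponds to $E$ under $\pi_i$. It exists because $L_\beta\subseteq N$, and it is unique because $\kappa_i$ is standard. The set that it codes in $N$ is $\pi_{i+1}(a)$. So $\pi_{i+1}\leqT(\pi_i\oplus x)'$, which is the successor step.

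For limits we need uniformity. The name of $\kappa_i$ in $N$ is that of the least ordinal outside $\ran\pi_i$, and $(\pi_i\oplus x)''$ finds it. So $\pi_{i+1}\leqT(\pi_i\oplus x)'''$ uniformly in $i$. At a limit $i$, the map $\pi_i$ is the union of the earlier ones. By effective transfinite recursion, $\pi_{\mu+m}\leqT x^{(\mu+3m)}$ uniformly, where $\mu$ is $0$ or a limit and $m$ is finite. The case $m=0$ is the limit step.
\end{proof}

\begin{lemma}\label{lem:successor}
If $k=\nu+1$ and $x$ does not refute $N$, then there is a $\nu$-good ordinal.
\end{lemma}
\begin{proof}
Put $w=x^{(k)}$, $\lambda=\kappa_\nu$, $\kappa=\kappa_k$ and $\pi=\pi_k$. If $\lambda=\beta$, then $w$ decides $\ran\pi_\nu$. It then computes the set of nonstandard ordinals and hence a descending sequence. So $\lambda<\beta$. There are three cases.

\smallskip
\noindent\emph{Case 1: $\kappa^*<\beta$.} We show that $\kappa^*$ is good. Let $Q\subseteq L_\kappa$ and $L_{\kappa^*}\models\varphi(Q)$. Inside $L_\beta$, take an elementary substructure of $L_{\kappa^*}$ of size $\lambda$ that contains $(\lambda+1)\cup\{\kappa,Q\}$. It meets $L_\kappa$ in some $L_s$ with $s<\kappa$. Its collapse is $L_{s^*}$, and $Q$ collapses to $Q\cap L_s$. So $s$ reflects $(Q,\varphi)$.

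\smallskip
\noindent\emph{Case 2: $\kappa<\beta=\kappa^*$.} We show that this cannot happen. Call an ordinal $\xi$ of $N$ \emph{critical} if, for some $\Sigma_1$ formula $\psi$ and some $a\in L_\kappa$, it is least with $L^N_\xi\models\psi(a,\kappa)$.

The collapse of the $\Sigma_1$ hull of $L_\kappa\cup\{\kappa\}$ in $L_\beta$ fixes the generators, and so is the identity. Thus the hull is a $\Sigma_1$-elementary level above $\kappa$. As $\beta=\kappa^*$, it is all of $L_\beta$. Hence the critical ordinals are unbounded in $\beta$. By overspill, there is a nonstandard critical ordinal below every nonstandard ordinal.

The critical ordinal given by $\psi$ and $a$ is nonstandard exactly when $\psi(a,\kappa)$ fails in $L_\beta$. So $w$ can enumerate the nonstandard critical ordinals, using $t$ and $\pi$. It therefore computes a descending sequence, a contradiction.

\smallskip
\noindent\emph{Case 3: $\kappa=\beta$.} We check that $M=L_\gamma$, $\lambda$, $\kappa$ and $\pi$ form a challenge. Condition (C1) holds because $\kappa$ is countable in $L_\gamma$, and (C2) is clear.

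Suppose that (C3) fails, so that $R\in L_b^N$ for some nonstandard $b$. For each $\eta<\beta$, the isomorphism from $\eta$ onto an initial segment of $R$ belongs to $L^N_{b+b}$, since each step of its recursive definition takes only finitely many levels. By overspill, some nonstandard ordinal is isomorphic to an initial segment of $R$. This is impossible, because $R$ is a well-ordering.

So we have a challenge, and it does not succeed. In particular there are copies. With the notation of Lemma~\ref{lem:hull}, put
\[
\delta=\sup\{\delta(s)\mid s\text{ is a copy}\}.
\]
Then $L_\delta\models\kappa=\lambda^+$. By acceptability $L_\delta$ has no bounded subsets of $\kappa$ outside $L_\kappa$, so $\lambda$ is its $\omega_\nu$.

Suppose that $\delta$ is not good. Take $Q\in L_\delta$ with $Q\subseteq L_\kappa$ and a $\Pi_1$ formula $\varphi$ such that $L_\delta\models\varphi(Q)$ and no $s<\kappa$ reflects $(Q,\varphi)$ over $\lambda$. Choose a copy $r$ with $Q\in L_{\delta(r)}$, and choose $a\in L_\kappa$ with $Q=h(a,\kappa)$ in $L_{\delta(r)}$.

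The ordinal $r$ is nonstandard, so (S1) holds. The failure of reflection is a first order property of $(L_\kappa,Q)$. The map $j_r$ carries it to $(L^N_r,h(\pi a,r))$, so (S2) holds. For (S3), let $s$ be a copy for which $h(\pi a,s)$ is defined in $L^N_{s^*}$. Then $h(a,\kappa)$ is defined in $L_{\delta(s)}$, and it equals $Q$ by the absoluteness of $h$. Since $\delta(s)\leq\delta$ and $\varphi$ is $\Pi_1$, we have $L_{\delta(s)}\models\varphi(Q)$. Applying $j_s$ gives $L^N_{s^*}\models\varphi(h(\pi a,s))$.

Thus the challenge succeeds, a contradiction. So $\delta$ is good.
\end{proof}

\begin{theorem}\label{thm:reversal}
Over $\PCA$, if $\rho=3$ or $\rho=1+\nu+3$, then $\bS^0_{\rho+1}\TD$ implies $\bS^0_\rho\DET$.
\end{theorem}
\begin{proof}
Given a $\bS^0_\rho$ game, let $z$ compute its code and the corresponding well-ordering $k$. Let $X$ be the set of Lemma~\ref{lem:complexity}. By $\bS^0_{\rho+1}\TD$, some cone is contained in $X$ or disjoint from it. This statement is $\Sigma^1_2(z)$, so by Shoenfield absoluteness the base $y$ of the cone can be taken in $L[z]$.

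Choose a suitable $\gamma$ with $y\in L_\gamma$, and let $t$ be the theory of $L_\gamma$. Both $t$ and $t'$ lie in the cone. Lemma~\ref{lem:sound} gives $t\in X$, and so $t'\in X$. Hence there is a pointwise definable model $N$ that is not refuted by $t'$ and whose theory is Turing equivalent to $t'$.

The theory of each level $L_\xi$ with $\xi\leq\gamma$ is computable from $t$. So $N$ is ill-founded, by Lemma~\ref{lem:suitable}. If $k=0$, the game is determined by Lemma~\ref{lem:zero}. If $k=\nu+1$, it is determined by Lemma~\ref{lem:successor} and Corollary~\ref{cor:good}.
\end{proof}

\section{Over $\ACA$}

\begin{theorem}\label{thm:main}
The following are equivalent over $\ACA$ for each finite $\rho\geq3$, and over $\ATR$ for all countable ordinals $\rho=1+\nu+3$.
\begin{enumerate}
\item $\bS^0_\rho\DET$.
\item $\bP^0_\rho\MPT$.
\item $\bS^0_{\rho+1}\MPT$.
\item $\bS^0_{\rho+1}\TD$.
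\end{enumerate}
\end{theorem}
\begin{proof}
Each statement implies the next by Lemma~\ref{lem:easy}. Assume (4). Theorem~\ref{thm:MS} gives $\ATR$, Theorem~\ref{thm:pca} gives $\PCA$, and Theorem~\ref{thm:reversal} gives (1).
\end{proof}

\begin{corollary}\label{cor:borel}
Over $\ATR$, Borel determinacy, the pointed tree theorem for Borel sets and Borel Turing determinacy are equivalent.
\end{corollary}

\begin{remark}
Theorem~\ref{thm:main} fails for $\rho=2$, since $\ATR$ proves $\bS^0_3\TD$ while $\bS^0_2\DET$ implies $\PCA$. It also fails over $\RCA$: the $\omega$-model of the recursive sets has only one degree, so it satisfies Turing determinacy for every class.
\end{remark}

We turn to analytic sets. In $\mathrm{ZFC}$, the equivalence below follows from the theorems of Harrington \cite{Ha78} and Martin \cite{Ma70} on sharps. Our proof uses a pointed tree to turn strategies that win against few plays into one that wins against all. A related passage from countable sets of plays to all plays occurs in the transfer theorem of Kechris and Woodin \cite{KW}.

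For a game $G_A$ on $\{0,1\}$, let $Y_A$ be the set of all $\tau\oplus u$ such that $\tau$ is a strategy for {\bf II} and no play $p\leqT\tau\oplus u$ that follows $\tau$ belongs to $A$.

\begin{lemma}\label{lem:local}
Over $\ATR$, if $Y_A$ contains the paths of a pointed tree, then {\bf II} has a winning strategy in $G_A$.
\end{lemma}
\begin{proof}
Let $T$ be the tree, and identify the strategies for {\bf I} with the points of $2^\omega$. For such a strategy $\sigma$, write $T(\sigma)=\tau_\sigma\oplus u_\sigma$ and $p_\sigma=\sigma*\tau_\sigma$. As $T$ is pointed, $T(\sigma)$ computes $\sigma$ and hence $p_\sigma$. So $p_\sigma\notin A$.

The map $\sigma\mapsto p_\sigma$ is continuous, so its range $P$ is a compact set disjoint from $A$. Every strategy for {\bf I} allows a play in $P$. By open determinacy, {\bf II} has a strategy that keeps the play in $P$.
\end{proof}

\begin{theorem}\label{thm:analytic}
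Over $\ACA$, $\bS^1_1\MPT$ is equivalent to $\bS^1_1\DET$.
\end{theorem}
\begin{proof}
One direction is in Lemma~\ref{lem:easy}. Assume $\bS^1_1\MPT$. We have $\ATR$ by Theorem~\ref{thm:MS}, and Borel determinacy by Corollary~\ref{cor:borel}. After coding moves in binary and exchanging the players, it suffices to treat $G_A$ for a $\bP^1_1$ set $A\subseteq2^\omega$. Let $p\mapsto S_p$ be a continuous map to trees such that $p\in A$ if and only if $S_p$ is well-founded.

The set $Y_A$ is $\bS^1_1$ by $\Sigma^1_1$ choice. If it is cofinal, then {\bf II} wins by Lemma~\ref{lem:local}. Otherwise, fix a real $u$ that no member of $Y_A$ computes. Then for every strategy $\tau$ for {\bf II}, some play $p\leqT\tau\oplus u$ follows $\tau$ and belongs to $A$.

Write $W\preceq S$ if there is a strictly order preserving map from the tree $W$ into the tree $S$. Let $\mathcal W$ be the set of trees $W$ for which there is a strategy $\tau$ for {\bf II} such that $W\preceq S_p$ for all plays $p\leqT\tau\oplus u$ that follow $\tau$. This set is $\bS^1_1$, and by the choice of $u$ its members are well-founded. Hence there is a well-founded tree $W\notin\mathcal W$.

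Put $B=\{p\mid W\not\preceq S_p\}$. Recursion along $W$ gives a Borel code for $B$. Every tree maps into every ill-founded tree, so $B\subseteq A$. Since $W\notin\mathcal W$, each strategy for {\bf II} allows a play in $B$. By Borel determinacy, {\bf I} has a winning strategy in $G_B$, and this strategy also wins $G_A$.
\end{proof}

\begin{question}
Does Theorem~\ref{thm:main} hold for $\rho=\mu$, $\mu+1$ and $\mu+2$ when $\mu$ is a limit ordinal?
\end{question}

Figure~\ref{fig:summary} places the results next to what was known.

\begin{figure}[ht]
\[
\begin{array}{ccccc}
\bS^1_1\DET&\Longleftrightarrow&\bS^1_1\MPT&&\\
\Downarrow&&&&\\
\bS^0_{1+\nu+3}\DET&\Longleftrightarrow&\bP^0_{1+\nu+3}\MPT&\Longleftrightarrow&\bS^0_{1+\nu+4}\TD\\
\Downarrow&&&&\\
\bS^0_3\DET&\Longleftrightarrow&\bP^0_3\MPT&\Longleftrightarrow&\bS^0_4\TD\\
\Downarrow&&&&\\
\ATR&\Longleftrightarrow&\bP^0_1\MPT&\Longleftrightarrow&\bS^0_3\TD
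\end{array}
\]
\caption{Equivalences over $\ACA$, or over $\ATR$ when $\nu$ is infinite. The bottom row is from \cite{HSY} and \cite{MS}.}
\label{fig:summary}
\end{figure}

\end{document}
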